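\documentclass[leqno,10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sD}{{/\!\!\!\!D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ch}{Ch}
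\DeclareMathOperator{\GL}{GL}
\numberwithin{equation}{section}

\begin{document}

\title[Vafa-Witten Inequality and Plateau's Problem]{Noncommutative Geometry and Minimal Cycles. Vafa-Witten Inequality and Plateau's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a closed Riemannian manifold $M$ and a $K$-homology class $\xi$, we consider all the spectral triples in the class $\xi$ such that $\|[D,f]\|\leq\|df\|_\infty$. We prove that the infimum of their heat traces obeys a Weyl law in which the volume is replaced by the least mass of an integral cycle representing $\xi$. Moreover, the heat densities of almost minimizers concentrate on area-minimizing integral currents. This holds in every dimension and codimension, including for torsion classes. It determines, up to dimensional constants, how the optimal Vafa-Witten bounds for high eigenvalues depend on the metric. It also shows that the spectral action of gauge and Higgs fields is a variational approximation of the area functional in every even codimension.
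\end{abstract}

\maketitle

\section{Introduction}
The inequality of Vafa-Witten~\cite{VW} bounds the eigenvalues of coupled Dirac operators on a closed spin manifold independently of the connection (see also~\cite{At,Gr}). Moscovici~\cite{Mo} traced it back to Poincar\'e duality and proved it for spectral triples. Ponge-Wang~\cite{PW} extended it to twisted spectral triples, and bounded the first eigenvalue for a metric $k^{-2}g$ by a multiple of $\|k\|_\infty$. As stressed in~\cite{PW}, it is not clear which geometric quantity the Vafa-Witten bounds measure. For the first eigenvalue there are sharp comparisons with the round sphere~\cite{Ba,He}.

The aim of this paper is to identify this quantity for high eigenvalues. Let $M$ be a closed Riemannian manifold and $\xi$ a $K$-homology class of $M$. Instead of varying only the connection, we let $D$ range over the set $\cS(\xi)$ of \emph{all} spectral triples in the class $\xi$ such that $\|[D,f]\|\leq\|df\|_\infty$ for real-valued functions $f$. These operators need not be local, and no regularity is assumed. Let $d$ be the least dimension of a skeleton of $M$ carrying $\xi$, and suppose that $d\geq1$. Our main result (Theorem~\ref{thm:Plateau}) is the formula
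\begin{equation}\label{eq:intro}
 \inf_{D\in\cS(\xi)}\Tr e^{-tD^2}\ \sim\ \frac{2^{\lfloor d/2\rfloor}}{(4\pi t)^{d/2}}\,\bM(\xi)\qquad\text{as }t\to0^+,
\end{equation}
where $\bM(\xi)$ is the least mass of an integral $d$-cycle representing the leading term of $\xi$. The right-hand side is the Weyl term of a Dirac operator on a solution of the homological Plateau problem, although this solution may be singular and need not carry a Dirac operator. The solution itself can be recovered as well: the heat densities of almost minimizers subconverge to mass measures of area-minimizing cycles.

Formula~\eqref{eq:intro} follows from a compactness theorem for spectral triples (Theorem~\ref{thm:compactness}). Every limit of normalized heat densities dominates the mass measure of an integral cycle representing $\xi$, and every such mass measure is a limit. We also obtain a two-sided Vafa-Witten inequality (Theorem~\ref{thm:VW}). For large $j$ the supremum of $|\lambda_j(D)|$ over $\cS(\xi)$ is $(j/\bM(\xi))^{1/d}$, up to constants depending only on $\dim M$.

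The closest earlier results in noncommutative geometry are the obstructions to summability of Douglas-Voiculescu~\cite{DV} and the character formula of Connes~\cite[IV.2.$\gamma$]{Co}, which shows that the Dixmier volume of a sufficiently regular spectral triple is positive when its Hochschild class is nonzero. Like the arguments of~\cite{VW,Mo,PW}, they rest on index pairings or on the Chern character. They cannot give $\bM(\xi)$, which is not determined by the rational class of $\xi$. For instance, on $\R P^3$ there is a class all of whose index pairings vanish, and for which~\eqref{eq:intro} computes the systole.

When $M$ is spin and $\dim M-d$ is even, the infimum in~\eqref{eq:intro} may be taken over Dirac operators coupled with a connection and a Higgs field. The heat trace is then the spectral action of Chamseddine-Connes~\cite{CC}, and our results say that it approximates the area functional. Approximations of area by local energies go back to Modica-Mortola~\cite{MM}. They are known for Ginzburg-Landau type energies~\cite{ABO,JS}, and for Yang-Mills-Higgs energies in codimensions two and three~\cite{PPS1,PPS2}. The picture of a cycle as the locus where a Higgs field degenerates is that of D-branes in $K$-theory~\cite{Wi2}.

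The proof of the lower bound goes as follows. We embed $M$ into $\R^N$ and represent the Poincar\'e dual of $\xi$ by a family of operators parametrized by $\R^N$. This is a version of the spectral localizer of Loring and Schulz-Baldes~\cite{LS}. The main point is that the Chern form of this family, in the sense of Quillen~\cite{Qu}, is dominated pointwise by a smoothing of the heat density of $D$, with an asymptotically sharp constant. This combines the H\"older estimate familiar from the JLO cocycle~\cite{GS} with a parity constraint in the Clifford algebra. The Chern form then plays the role of the Jacobian in~\cite{ABO,JS}. Its periods on a generic grid are almost integers, and so it converges to an integral current. The upper bound is obtained by a Witten deformation~\cite{Wi1} along a polyhedral cycle.

The paper is organized as follows. In Section~\ref{sec:short}, we introduce short spectral triples. In Section~\ref{sec:mass}, we define the mass of a $K$-homology class. In Section~\ref{sec:localizer}, we estimate the Chern form of the localizer, and in Section~\ref{sec:cycles} we use the localizer to construct integral cycles. In Section~\ref{sec:Higgs}, we construct Higgs fields concentrating on a given cycle. The main results are proved in Section~\ref{sec:main}, and their applications are given in Section~\ref{sec:app}.

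Our results are asymptotic. The constant in~\eqref{eq:intro} is exact, but we do not determine the best constants for individual eigenvalues, nor the index from which the eigenvalue bounds hold.

\section{Short Spectral Triples. Examples}\label{sec:short}
In this section, we describe the operators under consideration. Throughout the paper $(M,g)$ is a closed connected Riemannian manifold of dimension $n$.

\begin{definition}
A short spectral triple over $M$ consists of a unital $*$-representation of $C(M)$ in a Hilbert space $\cH$ and a selfadjoint operator $D$ on $\cH$ such that
\begin{enumerate}
\item The operator $e^{-tD^2}$ is trace-class for all $t>0$.
\item Every real-valued $f\in C^\infty(M)$ preserves the domain of $D$, and $\|[D,f]\|\leq\|df\|_\infty$.
\end{enumerate}
It is even if $\cH$ has a $\Z_2$-grading $\Gamma$ commuting with $C(M)$ and anticommuting with $D$. It is odd if no grading is given.
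\end{definition}

Such a triple defines a class in $K_0(M)$ or $K_1(M)$. We denote by $\cS(\xi)$ the set of short spectral triples in the class $\xi$. We arrange the eigenvalues of $D$ so that $|\lambda_1(D)|\leq|\lambda_2(D)|\leq\cdots$, and we let $\cN_D(\lambda)$ be the number of them in $[-\lambda,\lambda]$.

\begin{example}
Let $W$ be a closed Riemannian spin$^c$ manifold with a smooth $1$-Lipschitz map to $M$. Any coupled Dirac operator on $W$ defines a short spectral triple over $M$.
\end{example}

\begin{example}\label{ex:Higgs}
Suppose that $M$ is spin. Let $E=E^+\oplus E^-$ be a Hermitian bundle with grading $\eps$ and an even Hermitian connection. A \emph{Higgs field} is an odd selfadjoint endomorphism $\Phi$ of $E$. The \emph{Dirac-Higgs operator}
\[
 D=\eps\sD_E+\Phi
\]
defines a short spectral triple, graded by the product of $\eps$ and the chirality when $n$ is even. Its class is the Poincar\'e dual of $[E^+]-[E^-]$.
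\end{example}

From now on we fix an integer $d$, $1\leq d\leq n$, and consider triples of the same parity as $d$.

\begin{definition}
The heat density of $D$ at time $t$ is the measure $\mu_{D,t}$ on $M$ given by
\[
 \int_Mf\,d\mu_{D,t}=2^{-\lfloor d/2\rfloor}(4\pi t)^{d/2}\Tr\big(fe^{-tD^2}\big),\qquad f\in C(M).
\]
\end{definition}

For the Dirac operator of a $d$-dimensional spin$^c$ submanifold, $\mu_{D,t}$ converges to the volume measure of the submanifold as $t\to0$.

\section{The Mass of a $K$-Homology Class}\label{sec:mass}
In this section, we define $\bM(\xi)$ and recall the facts on currents and Poincar\'e duality that we shall need. We regard $K_*$ as a $2$-periodic homology theory with compact supports.

\subsection{Leading cycles}
Let $Y$ be a $d$-dimensional CW-complex and $\zeta\in K_d(Y)$. The image of $\zeta$ in $K_d(Y,Y^{d-1})=C_d(Y;\Z)$ is a cellular cycle $c(\zeta)$, which we call the \emph{leading cycle} of $\zeta$. It is natural with respect to maps of $d$-dimensional complexes.

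The \emph{dimension} of a nonzero class $\xi\in K_i(M)$ is the least $d$ such that $\xi$ comes from the $d$-skeleton of $M$. It has the parity of $i$, since $K_i(Y^k,Y^{k-1})=0$ when $k-i$ is odd. Until Section~\ref{sec:app} we let $\xi$ be a class of dimension $d\geq1$.

\begin{definition}
The set $\cC(\xi)\subset H_d(M;\Z)$ consists of the classes $f_*c(\zeta)$, where $f:Y\to M$ is a map from a finite $d$-dimensional complex and $\zeta\in K_d(Y)$ satisfies $f_*\zeta=\xi$.
\end{definition}

Every element of $\cC(\xi)$ is rationally equal to $\Ch_d(\xi)$. In particular, $\cC(\xi)$ has a single element when $H_d(M;\Z)$ is torsion-free.

\begin{lemma}\label{lem:lift}
Let $Y$ be the $d$-skeleton of a triangulation of $M$, and $P$ a simplicial cycle with $[P]\in\cC(\xi)$. Then $P=c(\zeta)$ for some $\zeta\in K_d(Y)$ mapping to $\xi$. Moreover, $0\notin\cC(\xi)$.
\end{lemma}
\begin{proof}
By cellular approximation there is $\zeta'\in K_d(Y)$ mapping to $\xi$ such that $P-c(\zeta')=\partial a$ for some simplicial chain $a$. Regard $a$ as an element of $K_{d+1}(M^{d+1},Y)$. Its boundary in $K_d(Y)$ has leading cycle $\partial a$ and vanishes in $K_d(M)$. Adding it to $\zeta'$ gives $\zeta$. If we could take $P=0$, then $\zeta$ would come from the $(d-1)$-skeleton, contrary to the definition of $d$.
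\end{proof}

\subsection{Integral cycles}
An \emph{integral cycle} is an integral current $S$ without boundary. We denote by $\|S\|$ its mass measure and by $\bM(S)$ its mass. By Federer-Fleming~\cite{FF}, a sequence of integral cycles with bounded masses and supports has a subsequence converging in the flat norm to an integral cycle. The mass is lower semicontinuous, and if the cycles lie in $M$, then they are eventually homologous to their limit in $H_d(M;\Z)$.

\begin{definition}
An integral cycle $S$ in $M$ represents $\xi$ when $[S]\in\cC(\xi)$. The mass of $\xi$ is
\[
 \bM(\xi):=\min\{\bM(S);\ S\text{ represents }\xi\}.
\]
\end{definition}

The minimum is attained by compactness, and it is positive by Lemma~\ref{lem:lift}.

\begin{proposition}[{See \cite[Prop.~4.1]{ABCD}}]\label{prop:approx}
Suppose that $M$ is oriented and let $S$ be an integral $d$-cycle with $[S]\neq0$. Then there are simplicial cycles $P_i$ of smooth triangulations of $M$, homologous to $S$, such that $P_i\to S$ in the flat norm and $\bM(P_i)\to\bM(S)$.
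\end{proposition}

It follows that $\|P_i\|\to\|S\|$ weakly. The statement is trivial when $d=n$.

\subsection{Poincar\'e duality}
Let $W$ be a spin manifold of dimension $d+p$, with $p$ even. For open sets $O\subset W$ we have Poincar\'e duality isomorphisms $K^0_c(O)\simeq K_d(O)$ compatible with inclusions (see, e.g., \cite{Ka}). Suppose that $W$ carries two dual cell decompositions. Let $Y$ be the $d$-skeleton of the first and $\Sigma$ the $(p-1)$-skeleton of the second. Then $W\setminus\Sigma$ deformation retracts onto $Y$ within the simplices of the barycentric subdivision. The preimage of the center of a $d$-cell is the dual open $p$-cell. As duality turns restriction to this $p$-cell into localization along it, we obtain the following standard fact.

\begin{lemma}\label{lem:duality}
Duality and retraction give an isomorphism $K^0_c(W\setminus\Sigma)\simeq K_d(Y)$. If $\alpha$ corresponds to $\zeta$, then the coefficient of $c(\zeta)$ on a $d$-cell is the restriction of $\alpha$ to the dual open cell, seen as an element of $K^0_c(\R^p)=\Z$.
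\end{lemma}

\section{The Localizer and its Chern Form}\label{sec:localizer}
In this section, we associate a closed differential form with a short spectral triple and bound it by the heat density.

We embed $M$ isometrically into $\R^N$, where $N>n$ and $p:=N-d$ is even. By Nash's theorem $N$ can be bounded in terms of $n$. Let $D\in\cS(\xi)$, and let $X=(X_1,\ldots,X_N)$ be the coordinate functions acting on $\cH$. In every system of orthonormal coordinates we have $\|[D,X_a]\|\leq1$.

Let $\gamma_0,\ldots,\gamma_N$ be anticommuting selfadjoint involutions of a Hermitian space $\bS$ of dimension $2^{\lceil N/2\rceil}$. We grade $\cH\otimes\bS$ by $\eps=\pm\Gamma\otimes\gamma_0$ if $N$ is even, and by $\eps=\pm i^{(N+1)/2}\gamma_0\cdots\gamma_N$ if $N$ is odd. The sign will be fixed in Lemma~\ref{lem:PD}. Given $t>0$ and $0<\kappa\leq1$, the \emph{localizer} is the family of odd selfadjoint operators
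\begin{equation}\label{eq:L}
 L(y)=\sqrt t\,D\gamma_0+\frac{\kappa}{\sqrt t}\sum_{a=1}^N(X_a-y_a)\gamma_a,\qquad y\in\R^N.
\end{equation}
They have compact resolvent, and
\begin{equation}\label{eq:L2}
 L(y)^2=H(y)+\kappa\sum_{a=1}^NV_a,\qquad H(y):=tD^2+\frac{\kappa^2}{t}|X-y|^2,\quad V_a:=[D,X_a]\gamma_0\gamma_a.
\end{equation}
In this section and the next, $C$ denotes constants depending only on $N$ and $\kappa$.

Let $\omega$ be the degree $p$ component of Quillen's Chern form,
\[
 \omega=c_p\Str\big[e^{-(\mathrm d+L)^2}\big]_{(p)},\qquad|c_p|=(2\pi)^{-p/2},
\]
where $c_p$ is the usual normalization of the Chern character. This is a smooth closed $p$-form on $\R^N$. In addition, set
\[
 \varrho(y)=\Big(\frac{\kappa^2}{\pi t}\Big)^{N/2}\int_Me^{-\kappa^2|x-y|^2/t}\,d\mu_{D,t}(x),
\]
so that $\int\varrho=\mu_{D,t}(M)$. The Golden-Thompson inequality gives
\begin{equation}\label{eq:GT}
 \Tr_\cH e^{-H(y)}\leq\Tr\big(e^{-tD^2}e^{-\kappa^2|X-y|^2/t}\big)=2^{-\lceil d/2\rceil}\kappa^{-N}(\pi t)^{p/2}\varrho(y).
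\end{equation}
As $\|V_a\|\leq1$, it follows that
\begin{equation}\label{eq:heatL}
 \Tr e^{-L(y)^2}\leq Ct^{p/2}\varrho(y).
\end{equation}

\begin{proposition}\label{prop:comass}
For all orthonormal vectors $w_1,\ldots,w_p$, we have
\[
 |\omega_y(w_1,\ldots,w_p)|\leq\beta(\kappa)\varrho(y),\qquad\beta(\kappa):=\Big(\frac{\sinh\kappa}{\kappa}\Big)^d(\cosh\kappa)^p.
\]
\end{proposition}
\begin{proof}
By rotating the coordinates and $\gamma_1,\ldots,\gamma_N$, we may assume that $w_1,\ldots,w_p$ are the last $p$ coordinate vectors. Write $(\mathrm d+L)^2=H+B$, where $B=\kappa\sum V_a-\kappa t^{-1/2}\sum\mathrm dy_b\,\gamma_b$. We have the Duhamel expansion
\[
 e^{-H-B}=\sum_{k\geq0}(-1)^k\int_{\Delta_k}e^{-s_0H}Be^{-s_1H}\cdots Be^{-s_kH}\,ds,
\]
where the simplex $\Delta_k$ has volume $1/k!$. We expand each factor $B$. A word contributing to $\omega(w_1,\ldots,w_p)$ contains each letter $\mathrm dy_b\gamma_b$, $b>d$, exactly once, and it contains each letter $V_a$ some number $k_a$ of times. Set $K=\sum k_a$, so that $k=K+p$. For given $(k_a)$ there are $k!/\prod k_a!$ such words.

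The operator $H$ acts trivially on $\bS$. The Clifford part of a word is $\pm\gamma_0^K\gamma_1^{l_1}\cdots\gamma_N^{l_N}$, where $l_a=k_a$ for $a\leq d$ and $l_a=k_a+1$ for $a>d$. We claim that the supertrace vanishes unless all the $l_a$ are odd. This is clear if $N$ is odd. If $N$ is even, then the trace of $\gamma_0^{K+1}\gamma_1^{l_1}\cdots\gamma_N^{l_N}$ vanishes unless all the exponents have the same parity. They cannot all be even, since $\sum l_a=K+p$ and $p$ is even. This proves the claim.

Thus $k_a$ is odd for $a\leq d$ and even for $a>d$. By H\"older's inequality the trace of the $\cH$-part of a word is bounded by $\Tr_\cH e^{-H}$. Summing $\prod\kappa^{k_a}/k_a!$ over the allowed multiplicities, we get
\[
 |\omega(w_1,\ldots,w_p)|\leq(2\pi)^{-p/2}\,2^{\lceil N/2\rceil}\,\kappa^pt^{-p/2}(\sinh\kappa)^d(\cosh\kappa)^p\Tr_\cH e^{-H}.
\]
As $\lceil N/2\rceil=\lceil d/2\rceil+p/2$, the result follows from~\eqref{eq:GT}.
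\end{proof}

Let $Q\subset\R^N$ be an oriented $p$-dimensional cube. If $L$ is invertible on $\partial Q$, then it has a family index $\ind_QL\in K^0(Q,\partial Q)=\Z$. We denote by $m(y)$ the number of eigenvalues of $L(y)$ in $(-2,2)$.

\begin{lemma}\label{lem:periods}
Suppose that $L^2\geq1$ on $\partial Q$. Then
\begin{gather}
 \Big|\ind_QL-\int_Q\omega\Big|\leq C\sqrt t\int_{\partial Q}\varrho,\label{eq:period}\\
 |\ind_QL|\leq Ct^{-p/2}\int_Qm.\label{eq:count}
\end{gather}
\end{lemma}
\begin{proof}
Near $\partial Q$ consider the transgression form
\[
 \eta=c_p\int_1^\infty\Str\big[Le^{-(\mathrm d+sL)^2}\big]_{(p-1)}\,ds.
\]
We expand the integrand around $s^2L^2$. Each term has $p-1$ factors $s\,\mathrm dL$, of norm at most $Cst^{-1/2}$. On $\partial Q$, for $0<\sigma\leq1$, we have the Schatten norm estimates
\[
 \big\|L^le^{-\sigma s^2L^2}\big\|_{1/\sigma}\leq\big(\sigma(s^2-1)\big)^{-l/2}e^{-\sigma(s^2-1)/2}\big(\Tr e^{-L^2}\big)^\sigma,\qquad l=0,1.
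\]
The singularities at $\sigma=0$ and $s=1$ are integrable. Therefore, H\"older's inequality and~\eqref{eq:heatL} give $|\eta|\leq C\sqrt t\,\varrho$ on $\partial Q$. To prove~\eqref{eq:period} it remains to see that
\begin{equation}\label{eq:Quillen}
 \ind_QL=\int_Q\omega-\int_{\partial Q}\eta.
\end{equation}
In finite dimension this is Quillen's formula for the relative Chern character~\cite{Qu} (see also~\cite[Sect.~3]{PV}). In general, write~\eqref{eq:L} as $L=L_0+A(y)$, and set $L_j=L_0+\Pi_jA(y)\Pi_j$ with $\Pi_j=1_{[0,j]}(D^2)$. As $L_0$ has compact resolvent, $(L_j-L)(L+i)^{-1}\to0$ in norm, uniformly on $Q$. Hence for large $j$ the segment from $L$ to $L_j$ is invertible on $\partial Q$, and $\ind_QL_j=\ind_QL$. The family $L_j$ is the direct sum of a finite-dimensional family and a constant invertible operator, so it satisfies~\eqref{eq:Quillen}. Moreover, $L_j^2\geq\frac12tD^2-\sup_Q\|A\|^2$, so the heat operators of $L_j$ converge to those of $L$ in all Schatten norms. We then obtain~\eqref{eq:Quillen} by dominated convergence.

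We now prove~\eqref{eq:count}. Let $\theta$ be a smooth odd nondecreasing function with $\theta=\pi$ on $[1,\infty)$, and set
\[
 e=\tfrac12\big(1+\eps\cos\theta(L)+\sin\theta(L)\big),\qquad e_0=\tfrac12(1-\eps).
\]
These are projections, $e=e_0$ on $\partial Q$, and $[e]-[e_0]$ is the usual representative of the index class. Thus $|\ind_QL|=C|\int_Q\Tr e(\mathrm de)^p|$. As $1+\cos\theta$ and $\sin\theta$ are smooth and supported in $[-1,1]$, we have $\|\partial_ae\|\leq Ct^{-1/2}$, and $e-e_0$ has rank at most $m(y)$ near $y$. Therefore $\partial_ae(y)$ has rank at most $2m(y)$, and~\eqref{eq:count} follows.
\end{proof}

\begin{lemma}\label{lem:m}
Let $\kappa=1$ and $R=4\sqrt{N+4}$. Then $\int_{\R^N}m\leq Ct^{N/2}\cN_D(Rt^{-1/2})$.
\end{lemma}
\begin{proof}
Let $\Pi$ and $\Pi_y$ be the spectral projections of $tD^2$ and $t^{-1}|X-y|^2$ for $[0,R^2]$. Let $\psi$ be a unit eigenvector of $L(y)$ with eigenvalue in $(-2,2)$. By~\eqref{eq:L2} we have $\langle H(y)\psi,\psi\rangle\leq N+4$. Hence $(1-\Pi)\psi$ and $(1-\Pi_y)\psi$ have norm at most $\frac14$, and so $\|\Pi\Pi_y\psi\|\geq\frac12$. Summing over an orthonormal set of such eigenvectors gives $m(y)\leq C\Tr(\Pi\Pi_y)$. As $\int\Pi_y\,dy$ is the scalar $Ct^{N/2}$, the result follows.
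\end{proof}

\section{Index Cycles}\label{sec:cycles}
In this section, we use the localizer to construct polyhedral cycles representing $\xi$.

Set $h=t^{1/(4d+4)}$ and $V=\{y;\ \dist(y,M)<h\}$. We assume that $t$ is small, in terms of $M$ and $\kappa$ only. Then by~\eqref{eq:L2} the operator $L(y)$ is invertible when $\dist(y,M)\geq h/2$. Moreover, the nearest point projection $\pi$ onto $M$ is defined and $2$-Lipschitz within distance $10Nh$ of $M$.

\begin{lemma}\label{lem:PD}
For a suitable universal choice of the sign of $\eps$, the class of $L$ in $K^0_c(V)$ is the Poincar\'e dual of the image of $\xi$ in $K_d(V)$.
\end{lemma}
\begin{proof}
The inverse of Poincar\'e duality is the slant product with the Thom class of the diagonal. On $M\times V$ this class is the pullback of the Bott element by $(x,y)\mapsto x-y$. Multiply the second term of~\eqref{eq:L} by a function of $y$ which is $\geq1$, equals $1$ when $\dist(y,M)\leq h/2$, and tends to infinity at $\partial V$. This does not affect the class of $L$. The second term is now an unbounded cycle representing the Thom class, and its commutator with $D$ is bounded relative to it. Therefore, the sum represents the Kasparov product of the Thom class with $\xi$ (see~\cite{KL}, and~\cite{Du} for the case of localizers).
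\end{proof}

For $v\in[0,h]^N$ consider the cubical grid with vertices $v+h\Z^N$, and let $\Sigma_v$ be its $(p-1)$-skeleton. We let $Q$ range over its $p$-cells. We denote by $Q^*$ the dual $d$-cell, oriented so that $Q\times Q^*$ is positively oriented. When $L$ is invertible on $\Sigma_v$, we define the \emph{index cycle}
\[
 P_v=\sum_Q(\ind_QL)\,Q^*.
\]

\begin{proposition}\label{prop:cycle}
The chain $P_v$ is an integral cycle supported within distance $10Nh$ of $M$, and $\pi_\#P_v$ represents $\xi$.
\end{proposition}
\begin{proof}
The family $L$ defines a class in $K^0_c(V\setminus\Sigma_v)$. By Lemma~\ref{lem:PD} its dual $\xi'\in K_d(V\setminus\Sigma_v)$ satisfies $\pi_*\xi'=\xi$. The retraction $r$ of $\R^N\setminus\Sigma_v$ onto the dual $d$-skeleton moves points by at most $\sqrt Nh$. It maps $V\setminus\Sigma_v$ into a finite subcomplex $Y$ lying within distance $10Nh$ of $M$, and $\pi\circ r$ is homotopic to $\pi$. Thus $\zeta=r_*\xi'\in K_d(Y)$ satisfies $\pi_*\zeta=\xi$. By Lemma~\ref{lem:duality} we have $c(\zeta)=P_v$.
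\end{proof}

The next two lemmas allow us to choose the grid.

\begin{lemma}\label{lem:grid}
Let $A,a>0$. Let $u\geq0$ be a Borel function such that $\int u\leq A$ and $u\geq at^{-p/2}$ wherever $m\neq0$. If $t$ is small enough in terms of $A$, $a$ and $N$, then on at least half of the cube $[0,h]^N$ we have
\begin{equation}\label{eq:grid}
 L^2\geq1\text{ on }\Sigma_v,\qquad h^{d+1}\int_{\Sigma_v}u+h^d\sum_Q\int_Qu\leq C\int u.
\end{equation}
\end{lemma}
\begin{proof}
By Fubini's theorem the left-hand side of the second inequality has mean value $\big(\binom N{p-1}+\binom Np\big)\int u$. Therefore this inequality holds on at least half of the cube. Take such a $v$, and suppose that $L(y)$ has an eigenvalue in $(-1,1)$ for some $y\in\Sigma_v$. As $\|L(y)-L(y')\|\leq t^{-1/2}|y-y'|$, we have $m\neq0$ on the ball $B(y,\sqrt t)$. Hence $at^{-1/2}\leq C\int_{\Sigma_v}u\leq CAt^{-1/4}$, which is impossible for small $t$.
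\end{proof}

The following is a form of the deformation theorem of~\cite{FF}. Set $P_v'=\sum_Q\big(\int_Q\omega\big)Q^*$.

\begin{lemma}\label{lem:deform}
For $v$ outside a quarter of $[0,h]^N$ and for all compactly supported smooth $d$-forms $\phi$, we have
\[
 \Big|P_v'(\phi)-\int\omega\wedge\phi\Big|\leq Ch\,\|\omega\|_{L^1}\|\nabla\phi\|_\infty.
\]
\end{lemma}
\begin{proof}
Assume that $\|\nabla\phi\|_\infty\leq1$. The mean value of $P'_v(\phi)$ is $\int\omega\wedge\bar\phi$, where $\bar\phi$ is the average of $\phi$ over cubes of side $h$. It differs from $\int\omega\wedge\phi$ by at most $Ch\|\omega\|_{L^1}$. As $\omega$ is closed, $\partial_a\omega=\mathrm d\iota_a\omega$. Using Stokes' formula twice we get
\[
 \frac{\partial}{\partial v_a}P'_v(\phi)=\sum_Q\int_Q\omega\int_{Q^*}\partial_a\phi\ \pm\ \sum_F\int_F\iota_a\omega\int_{F^*}\mathrm d\phi,
\]
where $F$ ranges over the $(p-1)$-cells. This is bounded by $b(v)=Ch^d\sum_Q\int_Q|\omega|+Ch^{d+1}\int_{\Sigma_v}|\omega|$, which is independent of $\phi$ and has mean value $C\|\omega\|_{L^1}$. Therefore $P'_v(\phi)$ differs from its mean by at most $C\int_{[0,h]^N}|v-v'|^{1-N}b(v')\,dv'$. The mean value of this function is at most $Ch\|\omega\|_{L^1}$, and Chebyshev's inequality completes the proof.
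\end{proof}

\section{Higgs Fields Concentrating on a Cycle}\label{sec:Higgs}
In this section, we assume that $M$ is spin and that $q:=n-d$ is even. We fix a smooth triangulation with $d$-skeleton $Y$ and a simplicial cycle $P=\sum n_\sigma\sigma$ representing $\xi$. For each $d$-simplex $\sigma$ we choose a smooth submersion $\nu_\sigma$ from a neighborhood of $\sigma$ to $\R^q$ which vanishes on $\sigma$. We write $\gamma(w)=\sum w_i\gamma_i$ for the selfadjoint Clifford multiplication on the graded spinor space of $\R^q$, and $\gamma^+(w)$ for its restriction to even spinors.

\begin{lemma}\label{lem:Higgs}
Up to changing the orientations of the $\nu_\sigma$, there are a smooth Hermitian bundle $E=E^+\oplus E^-$ with $[E^+]-[E^-]$ dual to $\xi$ and a Lipschitz Higgs field $\Phi$ such that
\begin{enumerate}
\item $\Phi^2\geq c\dist(\cdot,Y)^2$ for some $c>0$.
\item Near each interior point of a $d$-simplex $\sigma$, in a smooth unitary frame, $\Phi$ is the direct sum of $|n_\sigma|$ copies of $\gamma(\nu_\sigma)$ and an invertible field.
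\end{enumerate}
\end{lemma}
\begin{proof}
We construct the component $\Phi^+:E^+\to E^-$. If $q=0$, then the ranks of $E^\pm$ differ by $|n_\sigma|$. On each $n$-simplex $\sigma$ we then take $\Phi^+$ to be $\dist(\cdot,\partial\sigma)$ times a constant matrix of maximal rank.

Suppose that $q\geq2$, and let $\Sigma$ be the dual $(q-1)$-skeleton. By Lemmas~\ref{lem:lift} and~\ref{lem:duality} the dual of $\xi$ lifts to a class in $K^0(M,\Sigma)$ whose restriction to the dual cell $\sigma^*$ is $n_\sigma$. We represent it by a smooth morphism $\varphi:E^+\to E^-$ which is invertible over $\Sigma$. The rank $r$ of $E^\pm$ may be taken as large as we wish. We fix Hermitian connections on $E^\pm$.

The manifold $M$ is the union of the joins $B_\sigma=\sigma*\partial\sigma^*$, which meet only along the sets $\partial\sigma*\partial\sigma^*$. We write the points of $B_\sigma$ as
\[
 z=(1-\rho)y+\rho\ell,\qquad y\in\sigma,\quad\ell\in\partial\sigma^*,\quad0\leq\rho\leq1.
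\]
The function $\rho$ is Lipschitz on $M$ and comparable to $\dist(\cdot,Y)$. The map $\ell$ is well defined on $M\setminus Y$ and $|\nabla\ell|=O(1/\rho)$. The map $y$ is Lipschitz where $\rho\leq\frac12$. For $z\notin Y$ let $G(z)$ be the parallel transport of $\varphi(\ell)$ along the segment from $\ell$ to $z$. Then $\rho G$ is Lipschitz on $M$.

Choose smooth unitary frames of $E^\pm$ near the contractible set $B_\sigma$. In these frames $G$ is a Lipschitz map $\sigma\times\partial\sigma^*\times[0,1]\to\GL_r$, and its class in $\pi_{q-1}(\GL_r)=\Z$ is $\pm n_\sigma$. As the simplices are smoothly embedded, for small $\rho_0\leq\frac12$ the map $\nu_\sigma/\rho$ extends to a nowhere vanishing Lipschitz map on $\sigma\times\partial\sigma^*\times[0,\rho_0]$. It has degree $\pm1$, since $\partial\sigma^*$ is a linking sphere of $\sigma$. Recall that $\gamma^+$ generates $\pi_{q-1}(\GL_\infty)$. Therefore, for one of the orientations of $\nu_\sigma$, there is on this set a Lipschitz homotopy $G_s$ of maps to $\GL_r$ with
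\[
 G_0=G,\qquad G_1=\gamma^+(\nu_\sigma/\rho)^{\oplus|n_\sigma|}\oplus1.
\]
Let $\delta(y)$ be $\rho_0$ times the smallest barycentric coordinate of $y$. Let $\chi$ be a Lipschitz function with values in $[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty]$. On $B_\sigma$ set
\[
 \Phi^+=\rho\,G_{\chi(\rho/\delta)}+\big(0\oplus(\tfrac12\delta-\rho)_+\big).
\]
Where $\rho\geq\delta$ this is $\rho G$, so these definitions fit together. As the gradient of $\chi(\rho/\delta)$ is $O(1/\rho)$, the field $\Phi^+$ is Lipschitz. Its inverse is $O(1/\rho)$, and where $\rho<\delta/2$ it is equal to $\gamma^+(\nu_\sigma)^{\oplus|n_\sigma|}\oplus\frac12\delta$. The proof is complete.
\end{proof}

For $y\in\sigma$ let $a_1(y),\ldots,a_q(y)>0$ be the singular values of $d\nu_\sigma(y)$.

\begin{proposition}\label{prop:Witten}
Let $\tau>0$ and $D_t=\eps\sD_E+\tau t^{-1}\Phi$. As $t\to0$, we have the weak convergence
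\[
 \mu_{D_t,t}\longrightarrow\Big(\prod_{i=1}^q\coth(\tau a_i)\Big)\|P\|.
\]
\end{proposition}
\begin{proof}
Let $\mu=\Theta\vol_d|_Y$ be the measure on the right, and let $f\in C(M)$ be real-valued. For an open set $U$, let $Z_t(U)$ be $2^{-\lfloor d/2\rfloor}(4\pi t)^{d/2}\Tr e^{-tD_t^2-f}$, computed with Dirichlet conditions on $U$. It is enough to show that
\begin{equation}\label{eq:Z}
 Z_t(M)\longrightarrow\int e^{-f}d\mu.
\end{equation}
Indeed, if we replace $f$ by $sf$, then both sides are convex in $s$, and so their derivatives at $s=0$ converge as well.

By the Lichnerowicz formula, in the sense of quadratic forms,
\begin{equation}\label{eq:Lich}
 tD_t^2=t\nabla^*\nabla+\tau^2t^{-1}\Phi^2+\tau\eps\,c(\nabla\Phi)+O(t),
\end{equation}
where $c$ is the Clifford multiplication of $M$. The min-max principle gives $\sum Z_t(U_i)\leq Z_t(M)$ when the $U_i$ are disjoint. Combined with the IMS localization formula, it gives $Z_t(M)\leq e^{O(t)}\sum Z_t(U_i)$ when the $U_i$ form a finite cover.

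The third term in~\eqref{eq:Lich} is bounded. Hence Kato's inequality, the Golden-Thompson inequality and Lemma~\ref{lem:Higgs}(1) show that $Z_t(U)\leq C't^{-q/2}\int_Ue^{-c\tau^2\dist(z,Y)^2/t}dz$. Thus,
\begin{equation}\label{eq:rough}
 \limsup_{t\to0}Z_t(U)\leq C''\vol_d(Y\cap\overline U),
\end{equation}
where $C''$ does not depend on $U$.

Let $y$ be an interior point of $\sigma$, and $U$ the ball of center $y$ and small radius $r$. We work in the frame of Lemma~\ref{lem:Higgs}(2). Replacing the connection of $E$ by the trivial one changes $\sqrt tD_t$ by $O(\sqrt t)$, and it splits the operator. The summand on which $\Phi$ is invertible contributes $o(1)$ as $t\to0$. After a rotation of $\R^q$ we have coordinates $(u,w)$, orthonormal at $y$, in which $\nu_\sigma=(a_1w_1,\ldots,a_qw_q)$ with $a_i=a_i(y)$. Given $\delta>0$, for small $r$ and $t$ the other summand of~\eqref{eq:Lich} lies between the two forms
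\[
 (1\pm\delta)\Big(-t\Delta_u+\sum_{i=1}^q\big(-t\partial_{w_i}^2+\tau^2t^{-1}a_i^2w_i^2\big)\Big)+\tau\sum_{i=1}^qa_i\vartheta_i\pm\delta .
\]
Here $\vartheta_i=c(dw_i)\otimes\eps\gamma_i$ are commuting selfadjoint involutions, and every product of distinct $\vartheta_i$ is traceless. They act on a space of dimension $2^{\lfloor n/2\rfloor+q/2}|n_\sigma|=2^{\lfloor d/2\rfloor+q}|n_\sigma|$. Therefore the trace of $e^{-\tau\sum a_i\vartheta_i}$ is $2^{\lfloor d/2\rfloor}|n_\sigma|\prod2\cosh(\tau a_i)$. The $i$-th oscillator has heat trace $(2\sinh\tau a_i)^{-1}$, and its eigenfunctions live at the scale $\sqrt t$. We compare $U$ with inscribed and circumscribed cylinders and apply Weyl's law in the variable $u$. We find that the upper and lower limits of $Z_t(U)$ as $t\to0$ are both of the form
\begin{equation}\label{eq:fine}
 \big(e^{-f(y)}\Theta(y)+o(1)\big)\vol_d(Y\cap U)\qquad\text{as }r\to0.
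\end{equation}

Given $\delta>0$, Vitali's covering theorem provides finitely many disjoint balls on which the error in~\eqref{eq:fine} and the oscillation of $e^{-f}\Theta$ are less than $\delta$, and which cover $Y$ up to a set of $d$-volume less than $\delta$. These balls give the lower bound in~\eqref{eq:Z}. For the upper bound we add to them the complement of slightly smaller closed balls, which we estimate by~\eqref{eq:rough}. Letting $\delta\to0$ proves~\eqref{eq:Z}.
\end{proof}

\section{The Spectral Plateau Problem. Main Results}\label{sec:main}
In this section, we prove our main results. Recall that $M$ is an arbitrary closed connected Riemannian manifold and that $\xi$ is a $K$-homology class of dimension $d\geq1$.

\begin{theorem}\label{thm:compactness}
The following holds.
\begin{enumerate}
\item Let $D_j\in\cS(\xi)$ and $t_j\to0$ be such that $\mu_{D_j,t_j}$ converges weakly to a finite measure $\mu$. Then there is an integral cycle $S$ representing $\xi$ such that $\|S\|\leq\mu$.
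\item For every integral cycle $S$ representing $\xi$, there are $D_t\in\cS(\xi)$ such that $\mu_{D_t,t}\to\|S\|$ weakly as $t\to0$. If $M$ is spin and $n-d$ is even, then they can be taken to be Dirac-Higgs operators with smooth coefficients.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Fix $\kappa\in(0,1]$, and let $\omega_j$, $\varrho_j$ and $h_j$ be associated with $(D_j,t_j)$ as in Sections~\ref{sec:localizer} and~\ref{sec:cycles}. The integrals $\int\varrho_j$ are bounded and $\varrho_j\,dy\to\mu$ weakly. By Proposition~\ref{prop:comass} the norms $\|\omega_j\|_{L^1}$ are bounded. By~\eqref{eq:heatL} we may apply Lemma~\ref{lem:grid} to $u=\varrho_j$, with $A$ and $a$ independent of $j$. Thus for large $j$ there is a grid satisfying both~\eqref{eq:grid} and the estimate of Lemma~\ref{lem:deform}. Let $P_j$ and $P_j'$ be the corresponding chains. By~\eqref{eq:grid} the masses of the $P_j'$ are bounded, and by~\eqref{eq:period} we have
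\[
 \bM(P_j-P_j')\leq Ch_j^d\sqrt{t_j}\int_{\Sigma_v}\varrho_j=O\big(\sqrt{t_j}/h_j\big)\longrightarrow0.
\]
Hence the $P_j$ are integral cycles of bounded mass. Passing to a subsequence, they converge in the flat norm to an integral cycle $S_\kappa$ supported in $M$. As $\pi_\#P_j\to S_\kappa$, Proposition~\ref{prop:cycle} shows that $S_\kappa$ represents $\xi$. Moreover, by Lemma~\ref{lem:deform},
\[
 S_\kappa(\phi)=\lim_{j\to\infty}\int\omega_j\wedge\phi\qquad\text{for all test forms }\phi.
\]

Let $\alpha$ be a simple unit $d$-covector on $\R^N$. Proposition~\ref{prop:comass} gives $|S_\kappa(f\alpha)|\leq\beta(\kappa)\int|f|\,d\mu$ for all test functions $f$. This means that
\[
 |\langle\vec S_\kappa,\alpha\rangle|\,\|S_\kappa\|\leq\beta(\kappa)\mu,
\]
where $\vec S_\kappa$ is the orienting $d$-vector field. As $S_\kappa$ is rectifiable, $\vec S_\kappa$ is a simple unit $d$-vector almost everywhere. Taking the supremum over a countable dense set of covectors $\alpha$, we get $\|S_\kappa\|\leq\beta(\kappa)\mu$. Finally, $\beta(\kappa)\to1$ as $\kappa\to0$. A limit point $S$ of the $S_\kappa$ then represents $\xi$ and satisfies $\|S\|\leq\mu$.

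(2) Suppose first that $M$ is spin and $n-d$ is even. We approximate $S$ by simplicial cycles $P$ as in Proposition~\ref{prop:approx}, and we apply Proposition~\ref{prop:Witten} to each of them. The limit measure there tends to $\|P\|$ as $\tau\to\infty$. A diagonal argument then gives operators with $\mu_{D_t,t}\to\|S\|$. For fixed $t$ the heat density depends continuously on the Higgs field in the uniform norm, so we may take the Higgs fields to be smooth.

In general, let $\widetilde M$ be the unit sphere bundle of $\nu\oplus\R$, where $\nu$ is the normal bundle of $M$ in $\R^N$. It is stably parallelizable, hence spin, and $\dim\widetilde M-d=p$ is even. With the connection metric, the projection $\widetilde M\to M$ is a Riemannian submersion, and the section $\iota=(0,1)$ is an isometric embedding. As $M$ is a retract of $\widetilde M$, the class $\iota_*\xi$ has dimension $d$. We apply the first case to $\iota_*\xi$ and $\iota_\#S$, and we restrict the resulting triples to $C^\infty(M)\subset C^\infty(\widetilde M)$. The proof is complete.
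\end{proof}

\begin{theorem}\label{thm:Plateau}
We have
\[
 \lim_{t\to0}\ (4\pi t)^{d/2}\inf_{D\in\cS(\xi)}\Tr e^{-tD^2}=2^{\lfloor d/2\rfloor}\,\bM(\xi).
\]
If $t_j\to0$ and $D_j\in\cS(\xi)$ realize this limit, then a subsequence of $\mu_{D_j,t_j}$ converges weakly to $\|S\|$, where $S$ is an integral cycle of least mass among those representing $\xi$. If $M$ is spin and $n-d$ is even, then the same holds with the infimum taken over the Dirac-Higgs operators in the class $\xi$.
\end{theorem}
\begin{proof}
The upper bound is Theorem~\ref{thm:compactness}(2) applied to a cycle of least mass. Conversely, let $\mu_{D_j,t_j}(M)$ be bounded, and pass to a subsequence with weak limit $\mu$. By Theorem~\ref{thm:compactness}(1) we have $\mu\geq\|S\|$ for some $S$ representing $\xi$. Hence $\mu(M)\geq\bM(S)\geq\bM(\xi)$. If $\mu(M)=\bM(\xi)$, then $S$ has least mass and $\mu=\|S\|$.
\end{proof}

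We now turn to the optimal Vafa-Witten bounds,
\[
 \Lambda_j(\xi):=\sup\{|\lambda_j(D)|;\ D\in\cS(\xi)\}.
\]

\begin{theorem}\label{thm:VW}
There is a constant $C_n$, depending only on $n$, such that for all sufficiently large $j$ we have
\[
 C_n^{-1}\Big(\frac{j}{\bM(\xi)}\Big)^{1/d}\leq\Lambda_j(\xi)\leq C_n\Big(\frac{j}{\bM(\xi)}\Big)^{1/d}.
\]
\end{theorem}
\begin{proof}
We take $\kappa=1$, so that all the constants $C$ depend only on $n$. Let $D\in\cS(\xi)$ and set $u=t^{-p/2}m$. We claim that $\bM(\xi)\leq C\int u$ for $t\leq t_0$, where $t_0$ is independent of $D$. We may assume that $\int u\leq\bM(\xi)$. Then Lemma~\ref{lem:grid} applies with $A=\bM(\xi)$ and $a=1$. For a grid satisfying~\eqref{eq:grid}, Proposition~\ref{prop:cycle} and~\eqref{eq:count} give
\[
 \bM(\xi)\leq2^d\,\bM(P_v)=2^dh^d\sum_Q|\ind_QL|\leq Ch^d\sum_Q\int_Qu\leq C\int u.
\]
This proves the claim. Combining it with Lemma~\ref{lem:m}, we get
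\[
 \bM(\xi)\leq Ct^{d/2}\cN_D(Rt^{-1/2})\qquad\text{for all }t\leq t_0\text{ and }D\in\cS(\xi).
\]
Choosing $t$ so that $Ct^{d/2}j=\bM(\xi)$ yields the upper bound.

Conversely, by Theorem~\ref{thm:Plateau}, for each small $t$ there is $D\in\cS(\xi)$ such that
\[
 \cN_D(t^{-1/2})\leq e\Tr e^{-tD^2}\leq Ct^{-d/2}\bM(\xi).
\]
If we choose $t$ so that the right-hand side is $j/2$, then $|\lambda_j(D)|>t^{-1/2}$. This gives the lower bound.
\end{proof}

\section{The Spectral Plateau Problem. Geometric Applications}\label{sec:app}
In this section, we specialize the above results to torsion classes, conformal changes of metric, and calibrated submanifolds.

\subsection{Torsion classes and systoles}
The inequalities of~\cite{Mo,PW} assume that an index pairing is rationally nondegenerate. Within a fixed class the exact condition is the following.

\begin{corollary}
Let $\xi$ be any class in $K_0(M)$ or $K_1(M)$. Then $\Lambda_1(\xi)<\infty$ if and only if $\xi\neq0$.
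\end{corollary}
\begin{proof}
If $\xi$ has dimension $\geq1$, this follows from Theorem~\ref{thm:VW}. If it has dimension $0$, then every $D\in\cS(\xi)$ has nonzero index, and so $\Lambda_1(\xi)=0$. The zero class contains finite-dimensional triples on which $C(M)$ acts by evaluation at a point, and for these $|\lambda_1(D)|$ is arbitrarily large.
\end{proof}

\begin{example}
Let $g$ be any metric on $\R P^3$, and let $\xi$ be the element of order two of $K_1(\R P^3)=\Z\oplus\Z/2$. It pairs trivially with $K$-theory. It is the class of a projective line, so $d=1$ and $\bM(\xi)$ is the length $\operatorname{sys}(g)$ of a shortest noncontractible loop. Therefore,
\[
 \operatorname{sys}(g)=\lim_{t\to0}\sqrt{4\pi t}\ \inf\Tr e^{-t(\eps\sD_E+\Phi)^2},
\]
where the infimum is over all bundles $E$ such that $[E^+]-[E^-]$ has order two, and over all connections and Higgs fields on them.
\end{example}

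\subsection{Conformal changes of metric}
Let $\hat g=k^{-2}g$, where $k\in C^\infty(M)$ and $k>0$. The set $\cC(\xi)$ does not depend on the metric, and mass measures are multiplied by $k^{-d}$. We thus obtain the following result.

\begin{corollary}
For the metric $\hat g$, Theorems~\ref{thm:Plateau} and~\ref{thm:VW} hold with
\[
 \bM_{\hat g}(\xi)=\min\Big\{\int k^{-d}\,d\|S\|_g;\ S\text{ represents }\xi\Big\}.
\]
\end{corollary}

The maximum of $k$ controls the first eigenvalue in~\cite{PW}. For high eigenvalues its place is taken by the value of this weighted Plateau problem. For the class of a Dirac operator coupled with a bundle $E$ we have $d=n$, and the value is $\rk(E)\int_Mk^{-n}\,d\!\vol_g$. In this case the lower bound in Theorem~\ref{thm:Plateau} is an asymptotic form of the paramagnetism of spinors discussed in~\cite{HSS}.

\subsection{Calibrated submanifolds}
Let $W\subset M$ be a closed $d$-dimensional spin$^c$ submanifold which is calibrated by a closed form. For instance, $W$ may be a complex submanifold of a K\"ahler manifold. Let $\xi$ be the class of its Dirac operator. As $\Ch_d(\xi)=[W]\neq0$, this class has dimension $d$. Every cycle representing $\xi$ is homologous to $W$ over $\R$, and so $\bM(\xi)=\vol_d(W)$. Therefore, we arrive at the following extension of Wirtinger's inequality to spectral triples.

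\begin{corollary}
Every short spectral triple over $M$ in the $K$-homology class of $W$ satisfies
\[
 \liminf_{t\to0}\ (4\pi t)^{d/2}\Tr e^{-tD^2}\geq2^{\lfloor d/2\rfloor}\vol_d(W).
\]
Equality holds for the Dirac operator of $W$.
\end{corollary}

\begin{thebibliography}{99}
\bibitem{ABO} G.~Alberti, S.~Baldo, G.~Orlandi, \emph{Variational convergence for functionals of Ginzburg-Landau type}. Indiana Univ.\ Math.\ J.\ \textbf{54} (2005), 1411--1472.
\bibitem{ABCD} F.~Almgren, W.~Browder, G.~Caldini, C.~De Lellis, \emph{Optimal smooth approximation of integral cycles}. arXiv:2411.17678.
\bibitem{At} M.~Atiyah, \emph{Eigenvalues of the Dirac operator}. Lecture Notes in Math.\ 1111, Springer, 1985, 251--260.
\bibitem{Ba} C.~B\"ar, \emph{Dirac eigenvalues and the hyperspherical radius}. J.\ Eur.\ Math.\ Soc.\ (2026), online first.
\bibitem{CC} A.~Chamseddine, A.~Connes, \emph{The spectral action principle}. Comm.\ Math.\ Phys.\ \textbf{186} (1997), 731--750.
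\bibitem{Co} A.~Connes, \emph{Noncommutative geometry}. Academic Press, 1994.
\bibitem{DV} R.~Douglas, D.~Voiculescu, \emph{On the smoothness of sphere extensions}. J.\ Operator Theory \textbf{6} (1981), 103--111.
\bibitem{Du} K.~van den Dungen, \emph{A KK-theoretic note on the spectral localiser}. arXiv:2602.20961.
\bibitem{FF} H.~Federer, W.~Fleming, \emph{Normal and integral currents}. Ann.\ of Math.\ \textbf{72} (1960), 458--520.
\bibitem{GS} E.~Getzler, A.~Szenes, \emph{On the Chern character of a theta-summable Fredholm module}. J.\ Funct.\ Anal.\ \textbf{84} (1989), 343--357.
\bibitem{Gr} M.~Gromov, \emph{Positive curvature, macroscopic dimension, spectral gaps and higher signatures}. Progr.\ Math.\ 132, Birkh\"auser, 1996, 1--213.
\bibitem{He} M.~Herzlich, \emph{Extremality for the Vafa-Witten bound on the sphere}. Geom.\ Funct.\ Anal.\ \textbf{15} (2005), 1153--1161.
\bibitem{HSS} H.~Hogreve, R.~Schrader, R.~Seiler, \emph{A conjecture on the spinor functional determinant}. Nuclear Phys.\ B \textbf{142} (1978), 525--534.
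\bibitem{JS} R.~Jerrard, H.~M.~Soner, \emph{The Jacobian and the Ginzburg-Landau energy}. Calc.\ Var.\ Partial Differential Equations \textbf{14} (2002), 151--191.
\bibitem{KL} J.~Kaad, M.~Lesch, \emph{Spectral flow and the unbounded Kasparov product}. Adv.\ Math.\ \textbf{248} (2013), 495--530.
\bibitem{Ka} G.~Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}. Invent.\ Math.\ \textbf{91} (1988), 147--201.
\bibitem{LS} T.~Loring, H.~Schulz-Baldes, \emph{The spectral localizer for even index pairings}. J.\ Noncommut.\ Geom.\ \textbf{14} (2020), 1--23.
\bibitem{MM} L.~Modica, S.~Mortola, \emph{Un esempio di $\Gamma^-$-convergenza}. Boll.\ Un.\ Mat.\ Ital.\ B (5) \textbf{14} (1977), 285--299.
\bibitem{Mo} H.~Moscovici, \emph{Eigenvalue inequalities and Poincar\'e duality in noncommutative geometry}. Comm.\ Math.\ Phys.\ \textbf{184} (1997), 619--628.
\bibitem{PV} P.-E.~Paradan, M.~Vergne, \emph{Quillen's relative Chern character is multiplicative}. arXiv:math/0702575.
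\bibitem{PPS1} D.~Parise, A.~Pigati, D.~Stern, \emph{Convergence of the self-dual $U(1)$-Yang-Mills-Higgs energies to the $(n-2)$-area functional}. Comm.\ Pure Appl.\ Math.\ \textbf{77} (2024), 670--730.
\bibitem{PPS2} D.~Parise, A.~Pigati, D.~Stern, \emph{Nonabelian Yang-Mills-Higgs and Plateau's problem in codimension three}. Preprint, 2025.
\bibitem{PW} R.~Ponge, H.~Wang, \emph{Noncommutative geometry and conformal geometry. III. Vafa-Witten inequality and Poincar\'e duality}. Adv.\ Math.\ \textbf{272} (2015), 761--819.
\bibitem{Qu} D.~Quillen, \emph{Superconnections and the Chern character}. Topology \textbf{24} (1985), 89--95.
\bibitem{VW} C.~Vafa, E.~Witten, \emph{Eigenvalue inequalities for fermions in gauge theories}. Comm.\ Math.\ Phys.\ \textbf{95} (1984), 257--276.
\bibitem{Wi1} E.~Witten, \emph{Supersymmetry and Morse theory}. J.\ Differential Geom.\ \textbf{17} (1982), 661--692.
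\bibitem{Wi2} E.~Witten, \emph{D-branes and $K$-theory}. J.\ High Energy Phys.\ (1998), no.~12, 019.
\end{thebibliography}

\end{document}
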